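# The systematic-scan Gibbs sampler mixes in polylogarithmically many sweeps under isoperimetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goyal, Deligiannidis and Kantas showed that the systematic-scan Gibbs sampler on $\mathbb R^d$ mixes from a warm start in $O(d^4)$ sweeps when the target is log-smooth and both it and its conditionals satisfy Poincaré inequalities. Under a Cheeger inequality their bound is $O(d^2)$. We reduce both bounds to $O(\log^2 d)$ and prove a matching lower bound, including the dependence on the other parameters. Under log-Sobolev inequalities, each sweep contracts relative entropy at rate $\Omega(\log^{-4}d)$. To our knowledge, both upper bounds are new even for strongly log-concave targets. We also obtain the optimal random-scan rate without log-concavity, and we improve the general theorem of Goyal et al. under its own hypotheses.

## 1. Setting and results

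### 1.1 Notation

Let $\pi$ be a probability measure on $\mathbb R^d$, with $d\ge2$. The kernel $P_i$ resamples coordinate $i$ from $\pi(\cdot\mid x_{-i})$. It is an orthogonal projection in $L^2(\pi)$. The systematic-scan and random-scan kernels are
$$P_{\rm SS}=P_1P_2\cdots P_d,\qquad P_{\rm RS}=\frac1d\sum_{i=1}^dP_i .$$
One step of $P_{\rm SS}$ is a *sweep*. Our hypotheses are invariant under relabelling the coordinates, so the upper bounds hold for every scan order.

For a $\pi$-invariant kernel $P$, let $\|P\|_0$ be its norm on the mean-zero functions in $L^2(\pi)$. Define the relaxation time
$$K(P)=\frac1{1-\|P\|_0^2}.$$
Each step contracts the $\chi^2$-divergence by the factor $1-1/K(P)$. From an initial law with $d\mu/d\pi\le\Omega$, the total variation distance is therefore at most $\zeta$ after $2K(P)\log(\sqrt\Omega/\zeta)$ steps. The conductance is at least $1/(4K(P))$. Since $P_{\rm RS}$ is positive semidefinite, $K(P_{\rm RS})$ lies between $1/(2\,{\rm gap})$ and $1/{\rm gap}$.

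Write $H(\mu)={\rm KL}(\mu\,|\,\pi)$. We use the following hypotheses.

- **(S)** $\pi=e^{-U}dx$, and $\nabla U$ is $L$-Lipschitz.
- **(P)** $m\operatorname{Var}_\pi f\le\int|\nabla f|^2d\pi$ for locally Lipschitz $f$.
- **(LS)** $m\operatorname{Ent}_\pi f^2\le2\int|\nabla f|^2d\pi$ for locally Lipschitz $f$.
- **(CP)** Almost every conditional $\pi(\cdot\mid x_{-i})$ satisfies (P) with constant $c$.
- **(CT)** Almost every conditional $\eta=\pi(\cdot\mid x_{-i})$ satisfies $c\,W_2^2(\cdot,\eta)\le2\,{\rm KL}(\cdot\,|\,\eta)$.

Condition (CT) holds if the conditionals satisfy (LS) with constant $c$ [OV]. If $U$ is $m$-strongly convex, the last four conditions all hold with $c=m$.

Decreasing $m$ or $c$ preserves the hypotheses, so we take $0<m\le L$ and $0\le c\le L$. The value $c=0$ means that nothing is assumed about the conditionals. Put
$$\kappa=\frac Lm,\qquad \rho=\min\Big\{d,\frac Lc\Big\},\qquad \ell=\log_2\Big(1+\frac d\rho\Big)\ge1 .$$

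### 1.2 Previous results

Below, a bound on a warm-start mixing time means the factor multiplying $\log(\sqrt\Omega/\zeta)$, up to a universal constant.

**General targets.** The main results of Goyal, Deligiannidis and Kantas [GDK, Theorem 4.7 and Corollary 4.9] assume, for some $q\ge1$ and $\beta\in(0,1]$, that
$$p_q\,\|f-\pi f\|_{L^q(\pi)}^q\le\|\nabla f\|_{L^q(\pi)}^q,\qquad 
\|\pi(\cdot\mid x_{-i})-\pi(\cdot\mid y_{-i})\|_{\rm TV}\le M|x_{-i}-y_{-i}|^\beta. \tag{G}$$
Let $R=p_q^{-1/q}(Md)^{1/\beta}$. Their bound for the lazy systematic scan is $\max\{1,(4R)^{2q}\}$. For the random scan it is $d\log d\cdot\max\{1,(4R)^{2q}(3\log d)^{2q/\beta}\}$.

**Smooth targets.** Under (S), (P) and (CP), the bounds of [GDK] become $\kappa^2(L/c)^2d^4$ sweeps and $\kappa^2(L/c)^2(d\log d)^5$ random-scan steps. Under the stronger $L^1$-Poincaré inequality, which gives (P) with $m=p_1^2/4$, they are $\kappa(L/c)d^2$ and $\kappa(L/c)(d\log d)^3$.

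Lörler and Oberdörster [LO] recently bounded the spectral gap of Hit-and-Run beyond log-concavity. They note that their argument also covers the random-scan Gibbs sampler, at the cost of a further factor $d$.

**Strongly log-concave targets.** Ascolani, Lavenant and Zanella [ALZ] proved that the random scan contracts entropy at the sharp rate $1/(\kappa d)$. The scan comparison of Gaitonde and Mossel [GM] then gives $K(P_{\rm SS})=O(\kappa d^2)$. That comparison cannot be improved for general targets [GM, Kw].

**Targets with special structure.** Better systematic-scan bounds are known under Dobrushin conditions [WW] and for discrete systems of bounded degree [BR]. They are also known for Gaussians, where the mean follows the Gauss–Seidel iteration [RS]. For that iteration, Oswald [O] identified the logarithmic loss due to triangular truncation, and Sun and Ye [SY] showed that order $\kappa d$ sweeps can be necessary.

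### 1.3 New results

**Theorem 1 (variance).** Assume (S) and (P).

(a) $K(P_{\rm RS})\le(1+2\kappa)\,d$.

(b) If (CP) holds with $c\ge0$, then
$$K(P_{\rm SS})\le270\,\kappa\,\rho\,\ell^2 .$$

Thus $K(P_{\rm SS})=O(\kappa(L/c)\log^2d)$, and $K(P_{\rm SS})=O(\kappa d)$ with no assumption on the conditionals. No laziness is needed.

**Theorem 2 (entropy).** Assume (S) and (LS), and let $H(\mu)<\infty$.

(a) We have $H(\mu)\le(2+2\kappa)\sum_i\big(H(\mu)-H(\mu P_i)\big)$. Consequently
$$H(\mu P_{\rm RS})\le\Big(1-\frac1{(2+2\kappa)d}\Big)H(\mu).$$

(b) If (CT) holds with $c>0$, then
$$H(\mu P_{\rm SS})\le\Big(1-\frac1{54\,\kappa\,(L/c)\,\lceil\log_2d\rceil^4}\Big)H(\mu).$$

For example, let $U$ be $m$-strongly convex with minimiser $x_*$, and start from $\mu=\mathcal N(x_*,L^{-1}{\rm Id})$. Then $d\mu/d\pi\le\kappa^{d/2}$. By Theorem 2(b) and Pinsker's inequality, $O(\kappa^2\log^4d\cdot\log(d\kappa/\zeta))$ sweeps suffice. From this start, the earlier estimate $K=O(\kappa d^2)$ gives a bound cubic in $d$.

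**Theorem 3 (sharpness).**

(a) For all $d,L,m$, there is a Gaussian satisfying (S) and (LS) with $K(P_{\rm RS})\ge\kappa d/4$.

(b) If $33\le\rho\le\kappa$, there is a Gaussian satisfying all five hypotheses for which $P_{\rm SS}$ has a complex eigenvalue $\lambda$ on mean-zero functions with
$$K(P_{\rm SS})\ge\frac1{1-|\lambda|^2}\ge\frac{\kappa\rho\ell^2}{2300}.$$

Since (b) concerns an eigenvalue, Theorem 1(b) is also optimal as an asymptotic rate. Taking $c=m$, the worst-case relaxation time over strongly log-concave targets with condition number $\kappa$ is
$$\Theta\big(\kappa\,\min\{\kappa,d\}\,\log^2(2+d/\kappa)\big)\ \text{ sweeps}\qquad(d,\kappa\ge33).$$

**Theorem 4 (the hypotheses of [GDK]).** Assume only (G). Then
$$K(P_{\rm SS})\le\big(600(1+R)\big)^{\max\{q,2\}},\qquad K(P_{\rm RS})\le4d\,K(P_{\rm SS}).$$

The exponent of $R$ drops from $2q$ to $\max\{q,2\}$, which is a strict improvement for every $q>1$. For every $q\ge1$, the laziness and all factors of $\log d$ disappear.

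### 1.4 Method

During a sweep, coordinate $j$ is known to be in conditional equilibrium only at time $j$. Comparing all coordinates directly at one common time costs a power of $d$.

Instead, we attach to each block of coordinates a measure of its distance from equilibrium. This measure is subadditive when the block is split, and stable under small transports inside the block. At the midpoint of an interval of the scan, the left half has just been swept and the right half is about to be. Splitting there gives a recursion of depth $\log_2d$.

The dyadic recursion is modelled on the Rademacher–Menshov argument for triangular truncation. Duality combined with Bochner's identity is Hörmander's $L^2$ method, and Kook and Vempala [KV] used duality for coordinate Hit-and-Run on convex bodies. The idea of splitting a transport map into coordinate moves comes from [ALZ], who use triangular maps. We use Brenier maps.

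## 2. Proof of Theorem 1

Norms and inner products are those of $L^2(\pi)$, and $\mathcal C=C_c^\infty(\mathbb R^d)$. For a nonempty set $I\subseteq[d]$, let $\nabla_I$ and $\nabla_I^2$ be the gradient and Hessian in the coordinates of $I$.

### 2.1 A local functional

For $u\in\mathcal C$, put
$$A_iu=-\partial_i^2u+\partial_iU\,\partial_iu,\qquad A_I=\sum_{i\in I}A_i .$$
Integration by parts gives $P_iA_iu=0$, and $\langle A_iu,\phi\rangle=\langle\partial_iu,\partial_i\phi\rangle$ for Lipschitz $\phi$.

The function $A_iu$ is Lipschitz, and $\partial_jA_iu=A_i\partial_ju+\partial_{ij}U\,\partial_iu$ almost everywhere. Hence
$$\langle A_iu,A_ju\rangle=\|\partial_{ij}u\|^2+\int\partial_{ij}U\,\partial_iu\,\partial_ju\,d\pi. \tag{1}$$
Define the quadratic form
$$B_I(u)=\int\nabla_Iu^{\mathsf T}\,(L\,{\rm Id}-\nabla_I^2U)\,\nabla_Iu\,d\pi .$$
By (S), $0\le B_I(u)\le2L\|\nabla_Iu\|^2$. Summing (1) over $i,j\in I$ gives
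$$\Gamma_I(u):=\|A_Iu\|^2+B_I(u)=\sum_{i,j\in I}\|\partial_{ij}u\|^2+L\sum_{i\in I}\|\partial_iu\|^2. \tag{2}$$
For $f\in L^2(\pi)$, set
$$J_I(f,u)=2\langle f,A_Iu\rangle-\Gamma_I(u)=\|f\|^2-\|f-A_Iu\|^2-B_I(u), \tag{3}$$
$$N_I(f)=\Big(\sup_{u\in\mathcal C}J_I(f,u)\Big)^{1/2}\in[0,\|f\|].$$
We write $\|g\|_{-1,I}\le w$ if $|\langle g,\phi\rangle|\le w\|\nabla_I\phi\|$ for all $\phi\in\mathcal C$.

**Lemma 5.** If $g\in L^2(\pi)$ and $\|g\|_{-1,I}\le w$, there are $\psi_n\in\mathcal C$ with $A_I\psi_n\to g$ in $L^2(\pi)$ and $\limsup_n\|\nabla_I\psi_n\|\le w$.

*Proof.* We use a theorem of Wielens [W]. For locally Lipschitz $V$ on $\mathbb R^k$, the nonnegative operator $A=\sum_i(-\partial_i^2+\partial_iV\,\partial_i)$ is essentially self-adjoint on $C_c^\infty(\mathbb R^k)$ in $L^2(e^{-V})$. Equivalently, $(A+\varepsilon)C_c^\infty$ is dense for every $\varepsilon>0$.

It follows that $(A_I+\varepsilon)\mathcal C$ is dense in $L^2(\pi)$. Indeed, let $h$ be orthogonal to it. Test against $\phi(x_I)\chi(x_{-I})$, with $\chi$ an arbitrary test function and $\phi$ in a countable dense subset of $C_c^\infty(\mathbb R^I)$. For almost every $z$, the function $h(\cdot,z)$ is then orthogonal to $(A_I+\varepsilon)C_c^\infty(\mathbb R^I)$ in $L^2(e^{-U(\cdot,z)})$. So $h=0$.

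Choose $\psi\in\mathcal C$ with $\|(A_I+\varepsilon)\psi-g\|\le\varepsilon$. Pairing with $\psi$ gives
$$\|\nabla_I\psi\|^2+\varepsilon\|\psi\|^2\le w\|\nabla_I\psi\|+\varepsilon\|\psi\|.$$
By Young's inequality, the left side is at most $w^2+\varepsilon$. Thus $\|A_I\psi-g\|\le\varepsilon+\sqrt{\varepsilon(w^2+\varepsilon)}$. Let $\varepsilon\to0$. ∎

**Lemma 6.** Let $f,f'\in L^2(\pi)$.

(a) If $I=I_1\sqcup\dots\sqcup I_n$, then $N_I(f)^2\le\sum_aN_{I_a}(f)^2$.

(b) $N_{\{i\}}(f)\le\|f-P_if\|$.

(c) If $\pi f=0$, then $\|f\|^2\le(1+2\kappa)N_{[d]}(f)^2$.

(d) If $\|f'-f\|_{-1,I}\le w$ and $\big|\|f\|^2-\|f'\|^2\big|\le\Delta$, then
$$N_I(f)\le N_I(f')+\sqrt{2L}\,w+\sqrt{\Delta+4Lw^2}.$$

*Proof.* (a) The last expression in (2) shows that $\Gamma_I\ge\sum_a\Gamma_{I_a}$. Hence $J_I(f,u)\le\sum_aJ_{I_a}(f,u)$.

(b) Since $P_iA_iu=0$,
$$J_{\{i\}}(f,u)\le2\langle f-P_if,A_iu\rangle-\|A_iu\|^2\le\|f-P_if\|^2.$$

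(c) By (P), $\|f\|_{-1,[d]}\le\|f\|/\sqrt m$. Apply Lemma 5 to $f$ and take $u=t\psi_n$ in (3). This gives
$$N_{[d]}(f)^2\ge\big(2t-(1+2\kappa)t^2\big)\|f\|^2.$$
Choose $t=1/(1+2\kappa)$.

(d) Write $N=N_I(f)$, $N'=N_I(f')$ and $\theta=\sqrt{2L}\,w$. In the supremum defining $N$, we may restrict to those $u$ that maximise $J_I(f,\cdot)$ on the line $\mathbb Ru$. Such $u$ satisfy $J_I(f,u)=\Gamma_I(u)$, so $B_I(u)\le N^2$.

Apply Lemma 5 to $f'-f$. Then $f'-A_I(u+\psi_n)\to f-A_Iu$ and $\limsup B_I(\psi_n)\le\theta^2$. By Cauchy–Schwarz for the nonnegative form $B_I$,
$$\limsup_nB_I(u+\psi_n)\le B_I(u)+2N\theta+\theta^2.$$
The last expression in (3) now gives $N'^2\ge J_I(f,u)-\Delta-2N\theta-\theta^2$. Taking the supremum over $u$ yields $(N-\theta)^2\le N'^2+\Delta+2\theta^2$, which implies (d). ∎

Parts (a)–(c) give
$$\operatorname{Var}_\pi f\le(1+2\kappa)\sum_i\|f-P_if\|^2=(1+2\kappa)\,d\,\langle f,({\rm Id}-P_{\rm RS})f\rangle.$$
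This proves Theorem 1(a).

### 2.2 The recursion

Fix $f_0$ with $\pi f_0=0$. Put $f_i=P_if_{i-1}$ and $g_i=f_{i-1}-f_i$. For an integer interval $I=(a,b]\subseteq[d]$, let
$$\Delta_I=\sum_{i\in I}\|g_i\|^2=\|f_a\|^2-\|f_b\|^2.$$

**Lemma 7.** Let $I=(a,b]$.

(a) For $t\in\{a,b\}$, we have $N_I(f_t)\le\sqrt{|I|\,\Delta_I}$.

(b) If (CP) holds with $c>0$ and $a\le s,t\le b$, then $N_I(f_t)\le N_I(f_s)+4\sqrt{(L/c)\Delta_I}$.

*Proof.* (a) Since $f_j=P_jf_j$, we have $\langle f_j,A_ju\rangle=0$. Thus $\langle f_t,A_Iu\rangle=\sum_{j\in I}\langle f_t-f_j,A_ju\rangle$. Expanding the differences, with $A_\emptyset=0$,
$$\langle f_a,A_Iu\rangle=\sum_{i\in I}\langle g_i,A_{[i,b]}u\rangle,\qquad
\langle f_b,A_Iu\rangle=-\sum_{i\in I}\langle g_i,A_{(a,i)}u\rangle .$$
By (2), $\|A_Su\|^2\le\Gamma_S(u)\le\Gamma_I(u)$ for every $S\subseteq I$. So $|\langle f_t,A_Iu\rangle|\le\sqrt{|I|\Delta_I\,\Gamma_I(u)}$, and therefore $J_I(f_t,u)\le|I|\Delta_I$.

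(b) Since $P_ig_i=0$, condition (CP) gives
$$|\langle g_i,\phi\rangle|=|\langle g_i,\phi-P_i\phi\rangle|\le c^{-1/2}\|g_i\|\,\|\partial_i\phi\|.$$
Summing and using Cauchy–Schwarz, $\|f_s-f_t\|_{-1,I}\le\sqrt{\Delta_I/c}$. Also $\big|\|f_s\|^2-\|f_t\|^2\big|\le\Delta_I\le(L/c)\Delta_I$. Lemma 6(d) gives the claim, since $\sqrt2+\sqrt5<4$. ∎

Suppose $c>0$ and fix an integer $n\ge1$. We claim that for every $k\ge0$, every $I=(a,b]$ with $|I|\le2^kn$, and both $t\in\{a,b\}$,
$$N_I(f_t)\le C_k\sqrt{\Delta_I},\qquad C_k=\sqrt n+4k\sqrt{L/c}. \tag{4}$$
If $k=0$ or $|I|=1$, this follows from Lemma 7(a). Otherwise, split $I$ into nonempty intervals $I'=(a,s]$ and $I''=(s,b]$, each of size at most $2^{k-1}n$. The time $s$ is an endpoint of both. By Lemma 6(a) and induction,
$$N_I(f_s)^2\le N_{I'}(f_s)^2+N_{I''}(f_s)^2\le C_{k-1}^2\Delta_I.$$
Lemma 7(b) then gives (4).

Lemma 6(c) now yields
$$\|f_0\|^2\le(1+2\kappa)\,C_k^2\,\big(\|f_0\|^2-\|f_d\|^2\big)\qquad\text{whenever }2^kn\ge d.$$
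Here $f_d=P_{\rm SS}^*f_0$, and $\|P_{\rm SS}^*\|_0=\|P_{\rm SS}\|_0$. So $K(P_{\rm SS})\le3\kappa C_k^2$.

If $\rho=L/c<d$, take $n=\lceil\rho\rceil\le2\rho$ and $k=\lceil\log_2(d/\rho)\rceil\le2\ell$. Then
$$K(P_{\rm SS})\le3(\sqrt2+8)^2\kappa\rho\ell^2\le270\,\kappa\rho\ell^2.$$
If $\rho=d$, which includes the case $c=0$, Lemmas 6(c) and 7(a) give $K(P_{\rm SS})\le3\kappa d$ directly. This proves Theorem 1(b). ∎

## 3. Proof of Theorem 2

Under (LS), $\pi$ has sub-Gaussian tails. Every measure with $H<\infty$ therefore has a density and a finite second moment.

Suppose $\mu$ and $\nu$ have the same marginal outside $I$, written $\mu_{-I}=\nu_{-I}$. Define
$$W_I(\mu,\nu)^2=\inf\{\mathbb E|X-Y|^2:\ X\sim\mu,\ Y\sim\nu,\ X_{-I}=Y_{-I}\}.$$
This is the average of $W_2^2$ between the conditional laws given $x_{-I}$. By gluing couplings, $W_I$ satisfies the triangle inequality. For $\lambda\ge0$ and $H(\mu)<\infty$, put
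$$D_I^\lambda(\mu)=\sup\Big\{H(\mu)-H(\nu)-\frac\lambda2W_I(\mu,\nu)^2:\ H(\nu)<\infty,\ \nu_{-I}=\mu_{-I}\Big\}.$$
This quantity is nonincreasing in $\lambda$. By the chain rule for relative entropy,
$$D^0_{\{i\}}(\mu)=H(\mu)-H(\mu P_i)=\int{\rm KL}\big(\mu(\cdot\mid x_{-i})\,\big|\,\pi(\cdot\mid x_{-i})\big)\,d\mu_{-i}. \tag{5}$$

**Lemma 8.** If $I=I_1\sqcup\dots\sqcup I_n$, then $D_I^{\lambda+2L}(\mu)\le\sum_aD^\lambda_{I_a}(\mu)$.

*Proof.* Fix an admissible $\nu$. On each fibre $\{x_{-I}=z\}$, take the Brenier map from $\mu(\cdot\mid z)$ to $\nu(\cdot\mid z)$. These maps can be chosen measurably in $z$ [V, Corollary 5.22]. They form a map $T(x)=x+v(x)$ with
$$T_\#\mu=\nu,\qquad v_{-I}=0,\qquad\int|v|^2d\mu=W_I(\mu,\nu)^2.$$
Let $v^a$ be the projection of $v$ onto the coordinates of $I_a$. Put $T^a(x)=x+v^a(x)$ and $\nu^a=T^a_\#\mu$. Then $\nu^a_{-I_a}=\mu_{-I_a}$, and
$$\sum_aW_{I_a}(\mu,\nu^a)^2\le W_I(\mu,\nu)^2. \tag{6}$$

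Work on one fibre and identify measures with their densities. There, $T$ is the gradient of a convex function $\varphi$. By McCann's theorem [Mc, Theorem 4.4], there is a set $E$ of full conditional $\mu$-measure on which $\varphi$ has a positive definite Alexandrov Hessian $\Sigma(x)$ and
$$\mu(x)=\nu(Tx)\det\Sigma(x).$$

For distinct $x,y\in E$ we have $(Tx-Ty)\cdot(x-y)>0$. Otherwise $\varphi$ would be affine on $[x,y]$, contradicting $\Sigma(x)\succ0$. If $T^ax=T^ay$, then $x-y$ is supported in $I_a$ and $Tx-Ty$ vanishes on $I_a$, so $x=y$.

Thus $T^a$ is injective on $E$. It is approximately differentiable there, with Jacobian determinant $\det\Sigma_a>0$, where $\Sigma_a$ is the principal submatrix of $\Sigma$ indexed by $I_a$. By the change of variables formula for such maps [AGS, Lemma 5.5.3], $\nu^a$ has a density and
$$\mu(x)=\nu^a(T^ax)\det\Sigma_a(x).$$

Write $h_\eta=\log(d\eta/d\pi)$. We have shown that, $\mu$-almost everywhere,
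$$h_\nu(Tx)-h_\mu(x)=U(x+v)-U(x)-\log\det\Sigma,$$
$$h_{\nu^a}(T^ax)-h_\mu(x)=U(x+v^a)-U(x)-\log\det\Sigma_a.$$
Fischer's inequality gives $\det\Sigma\le\prod_a\det\Sigma_a$. Condition (S) gives
$$\sum_a\big(U(x+v^a)-U(x)\big)\le\nabla U(x)\cdot v+\frac L2|v|^2\le U(x+v)-U(x)+L|v|^2.$$
The negative part of each $h_{\nu^a}\circ T^a$ is $\mu$-integrable, because $t\log t\ge-1/e$. So we may integrate, and obtain
$$\sum_a\big(H(\nu^a)-H(\mu)\big)\le H(\nu)-H(\mu)+L\,W_I(\mu,\nu)^2.$$
In particular, each $H(\nu^a)$ is finite. Together with (6), this gives
$$H(\mu)-H(\nu)-\frac{\lambda+2L}2W_I(\mu,\nu)^2\le\sum_a\Big(H(\mu)-H(\nu^a)-\frac\lambda2W_{I_a}(\mu,\nu^a)^2\Big).$$
Take the supremum over $\nu$. ∎

**Lemma 9.** For $\lambda>0$, we have $H(\mu)\le(2+\lambda/m)\,D_{[d]}^\lambda(\mu)$.

*Proof.* Let $\nu_t$ be the Fokker–Planck flow started at $\mu$. Since $U$ is semiconvex, this is the Wasserstein gradient flow of $H$ [AGS, Sections 10.4 and 11.2]. In particular, $H(\nu_t)$ is absolutely continuous. For almost every $t$, the rate $-\frac d{dt}H(\nu_t)$ equals both the squared metric speed of $\nu_t$ and its Fisher information relative to $\pi$.

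Cauchy–Schwarz and (LS) therefore give
$$W_2(\mu,\nu_t)^2\le t\big(H(\mu)-H(\nu_t)\big),\qquad H(\nu_t)\le e^{-2mt}H(\mu).$$
Take $t=1/\lambda$ and use $1-e^{-x}\ge x/(1+x)$:
$$D_{[d]}^\lambda(\mu)\ge\frac12\big(1-e^{-2m/\lambda}\big)H(\mu)\ge\frac m{\lambda+2m}H(\mu).\qquad∎$$

Apply Lemma 9 with $\lambda=2L$, then Lemma 8 with the partition into singletons, and then (5). This gives the first inequality of Theorem 2(a). The second follows from convexity of $H$.

For part (b), put $\mu_0=\mu$ and $\mu_i=\mu_{i-1}P_i$. For $I=(a,b]$, now let $\Delta_I=H(\mu_a)-H(\mu_b)$.

**Lemma 10.** Assume (CT). If $I=(a,b]$, $a\le s,t\le b$ and $\lambda\ge0$, then
$$D_I^{\lambda+2L}(\mu_t)\le D_I^\lambda(\mu_s)+\Big(1+\frac{\lambda(\lambda+2L)}{2Lc}\Big)\Delta_I.$$

*Proof.* By (5) and (CT), $W_{\{i\}}(\mu_{i-1},\mu_i)^2\le(2/c)\Delta_{\{i\}}$. Glue the corresponding couplings between times $s$ and $t$. Each step moves a different coordinate, so the squared displacements add. Hence
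$$w^2:=W_I(\mu_s,\mu_t)^2\le\frac2c\Delta_I.$$
The same measures $\nu$ are admissible for $\mu_s$ and $\mu_t$. With $r=W_I(\mu_t,\nu)$, we have
$$\lambda W_I(\mu_s,\nu)^2\le\lambda(r+w)^2\le(\lambda+2L)r^2+\frac{\lambda(\lambda+2L)}{2L}w^2.$$
Combine this with $H(\mu_t)\le H(\mu_s)+\Delta_I$ and take the supremum over $\nu$. ∎

We claim that for $I=(a,b]$ with $|I|\le2^k$ and $t\in\{a,b\}$,
$$D_I^{4kL}(\mu_t)\le E_k\Delta_I,\qquad E_k=1+\frac{8L}c\sum_{j=1}^kj^2. \tag{7}$$
For $|I|=1$ this follows from (5). Otherwise, split $I$ at a time $s$ into two intervals of size at most $2^{k-1}$. Lemma 8 and induction give
$$D_I^{(4k-2)L}(\mu_s)\le E_{k-1}\Delta_I.$$
Lemma 10 with $\lambda=(4k-2)L$ increases the constant by $1+(8k^2-4k)L/c\le8k^2L/c$. This proves (7).

Take $k=\lceil\log_2d\rceil\ge1$. By Lemma 9 and (7),
$$H(\mu)\le(2+4k\kappa)E_k\Delta_{[d]}\le6k\kappa\cdot9k^3\frac Lc\,\big(H(\mu)-H(\mu P_{\rm SS})\big).$$
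This proves Theorem 2(b). ∎

## 4. Proof of Theorem 3

In this section the target is $\mathcal N(0,Q^{-1})$, and $\pi$ denotes the number. If $m\,{\rm Id}\preceq Q\preceq L\,{\rm Id}$, then (S), (P) and (LS) hold. The conditionals have variances $1/Q_{ii}$, so (CP) and (CT) hold if $Q_{ii}\ge c$ for all $i$.

**Part (a).** Let $e=d^{-1/2}(1,\dots,1)$ and $Q=L\,{\rm Id}-(L-m)ee^{\mathsf T}$. Then $Q_{ii}\ge L/2$. The function $f(x)=e\cdot x$ has variance $1/m$, while $\sum_i\|f-P_if\|^2\le2/L$. So the random-scan gap is at most $2/(\kappa d)$, and $K(P_{\rm RS})\ge\kappa d/4$.

**Part (b).** Let $r=2J+1$ be the least odd integer with $r\ge d/\rho$. Then $r\le3d/\rho\le d/11$. Put $\omega=e^{2\pi\mathrm i/d}$ and
$$Q=m\,{\rm Id}+(L-m)\Pi,\qquad\Pi_{st}=\frac1d\sum_{|j|\le J}\omega^{j(s-t)}.$$
The matrix $\Pi$ is a real orthogonal projection. The case $r=1$ is the example of [SY].

Write $Q_{st}=a_{s-t}$, with indices modulo $d$. The diagonal entry is $a_0=m+(L-m)r/d$. Since $m\le L/\rho$, it satisfies
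$$c\le L/\rho\le a_0\le4L/\rho. \tag{8}$$

*Reduction to a polynomial.* A sweep started at $x$ has mean $y=Gx$, determined by
$$\sum_{t\le s}a_{s-t}y_t+\sum_{t>s}a_{s-t}x_t=0\qquad(s\in[d]).$$
So $P_{\rm SS}$ acts on linear functions through $G^{\mathsf T}$. Every eigenvalue of $G$ is thus an eigenvalue of $P_{\rm SS}$ on mean-zero functions, and has modulus at most $1$.

If $x_t=z^{-t}$ and $y_t=z^{-d-t}$, the left side above equals $z^{-d-s}p(z)$, where
$$p(z)=\sum_{k=0}^{d-1}a_kz^k=m+\frac{L-m}d(1-z^d)S(z),\qquad S(z)=\sum_{|j|\le J}\frac1{1-\omega^jz}.$$
Therefore $\lambda=z^{-d}$ is an eigenvalue whenever
$$z^d=1+\frac\alpha{S(z)},\qquad\alpha=\frac{md}{L-m}\le\frac d{32}. \tag{9}$$

*Finding a root.* For complex $\eta$ with $|\eta|\le1/2$, let
$$z(\eta)=\omega^{J+1}\exp\big(d^{-1}\operatorname{Log}(1+\eta)\big).$$
Then $z(\eta)^d=1+\eta$, and $|\operatorname{Log}(1+\eta)|<1$. The numbers $\omega^jz(\eta)$, for $|j|\le J$, therefore have the form $e^{\sigma+\mathrm i\theta_k}$ with $k=1,\dots,r$, where
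$$|\sigma|\le\frac1d,\qquad\frac{5k}d\le\theta_k\le\frac{8k}d<1.$$
Hence
$$\operatorname{Im}\frac1{1-e^{\sigma+\mathrm i\theta_k}}=\frac{\sin\theta_k}{2\cosh\sigma-2\cos\theta_k}\ge\frac{(2/\pi)\theta_k}{2\sigma^2+\theta_k^2}\ge\frac1{2\theta_k}\ge\frac d{16k}.$$
With $h_r=\sum_{k\le r}1/k$, we get $|S(z(\eta))|\ge dh_r/16$.

The continuous map $\eta\mapsto\alpha/S(z(\eta))$ thus sends the disc $|\eta|\le1/2$ into itself. By Brouwer's theorem it has a fixed point, which gives a solution $z$ of (9).

*Size of the eigenvalue.* Since $|\lambda|\le1$, we have $|z|\ge1$. For $|w|\ge1$ and $w\ne1$, the real part of $1/(1-w)$ is at most $1/2$. So $\operatorname{Re}S(z)\le r/2$, and
$$1-|\lambda|^2\le|z^d|^2-1=\frac{2\alpha\operatorname{Re}S(z)+\alpha^2}{|S(z)|^2}\le\frac{256\,\alpha(r+\alpha)}{d^2h_r^2}=\frac{256\,m\,a_0}{(L-m)^2h_r^2}.$$
Now use (8), $L-m\ge\frac{32}{33}L$, and $h_r\ge\ln(1+r)\ge\ell\ln2$. They give
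$$\frac1{1-|\lambda|^2}\ge\frac{(\ln2)^2}{1089}\,\kappa\rho\ell^2\ge\frac{\kappa\rho\ell^2}{2300}.\qquad∎$$

## 5. Proof of Theorem 4

We turn a close coupling condition directly into a variance bound. This avoids the quadratic loss in Cheeger's inequality.

**Proposition 11.** Suppose $\pi$ satisfies the $L^q$-Poincaré inequality in (G). Let $P$ be a $\pi$-invariant kernel such that $x\mapsto P(x,\cdot)$ is continuous in total variation and
$$\|P(x,\cdot)-P(y,\cdot)\|_{\rm TV}\le\tfrac34\quad\text{whenever }|x-y|\le\delta.$$
Then, with $R=p_q^{-1/q}/\delta$, we have $K(P)\le(600(1+R))^{\max\{q,2\}}$.

*Proof.* If $F$ has median $0$, then $|F-a|\ge|a|$ with probability at least $1/2$. Therefore
$$\|F\|_q\le3\|F-a\|_q\qquad\text{for every }a\in\mathbb R. \tag{10}$$
Let $X\sim\pi$. Given $X$, let $Y$ and $Y'$ be independent with law $P(X,\cdot)$. Put
$$\mathcal E(f)=\|f\|_2^2-\|Pf\|_2^2=\mathbb E\big(f(Y)-Pf(X)\big)^2=\tfrac12\mathbb E\big(f(Y)-f(Y')\big)^2.$$
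Assume first that $q\ge2$.

*Step 1: a Lipschitz approximation.* Let $0\le f\le1$. Put $g=Pf$ and $s=2(P(f^2)-g^2)^{1/2}$. Both functions are bounded and continuous.

If $|x-y|\le\delta$, then $P(x,\cdot)$ and $P(y,\cdot)$ dominate a common measure $\eta$ of mass at least $1/4$. The triangle inequality in $L^2(\eta)$, applied to $f-g(x)$ and $f-g(y)$, gives
$$|g(x)-g(y)|\le s(x)+s(y). \tag{11}$$

Now let $\gamma$ be a polygonal path between arbitrary points $x$ and $y$. Cut it into consecutive arcs of length $\delta/2$ and one final shorter arc. Let $z_j$ minimise $s$ on the $j$th full arc, so that $\sum_js(z_j)\le(2/\delta)\int_\gamma s$. Consecutive points of $x,z_1,\dots,z_n,y$ are within distance $\delta$. Summing (11) gives
$$|g(x)-g(y)|\le s(x)+s(y)+\mathsf d(x,y),\qquad\mathsf d(x,y):=\frac4\delta\inf_\gamma\int_\gamma s.$$
As in McShane's extension, define
$$\tilde g(x)=\inf_y\{g(y)+s(y)+\mathsf d(x,y)\}.$$
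Then $|\tilde g-g|\le s$ and $|\tilde g(x)-\tilde g(y)|\le\mathsf d(x,y)$. So $\tilde g$ is bounded and Lipschitz, with $|\nabla\tilde g|\le4s/\delta$.

*Step 2: bounded functions.* Let $a=\pi\tilde g$. The Poincaré inequality for $\tilde g$ gives $\|g-a\|_q\le(1+4R)\|s\|_q$. Since $q\ge2$ and $0\le f\le1$,
$$\|s\|_q\le2\,\mathcal E(f)^{1/q},\qquad\|f(Y)-g(X)\|_q\le\mathcal E(f)^{1/q}.$$
Hence $\|f-a\|_q\le(3+8R)\mathcal E(f)^{1/q}$. If $f$ also has median $0$, then (10) gives
$$\pi(f=1)\le\Lambda\,\mathcal E(f),\qquad\Lambda=(24(1+R))^q. \tag{12}$$

*Step 3: Maz'ya's truncation.* Let $f\in L^2(\pi)$ have median $0$. For $k\in\mathbb Z$, put
$$f_k^\pm=\min\{(f^\pm-2^k)^+,2^k\}.$$
Since $\sum_{k,\pm}|f_k^\pm(y)-f_k^\pm(y')|=|f(y)-f(y')|$, we have $\sum_{k,\pm}\mathcal E(f_k^\pm)\le\mathcal E(f)$. Applying (12) to each $2^{-k}f_k^\pm$,
$$\operatorname{Var}_\pi f\le\|f\|_2^2\le16\sum_k4^k\,\pi(|f|\ge2^{k+1})\le16\Lambda\,\mathcal E(f).$$
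So $K(P)\le16\Lambda\le(96(1+R))^q$.

*Step 4: the case $q<2$.* Let $f$ be bounded and Lipschitz with median $0$. Apply (10) and the $L^q$-Poincaré inequality to $\operatorname{sgn}(f)|f|^{2/q}$, and then use Hölder's inequality:
$$\|f\|_2^{2/q}\le6\,p_q^{-1/q}\,\|f\|_2^{2/q-1}\|\nabla f\|_2.$$
Thus the $L^2$-Poincaré inequality holds for bounded Lipschitz functions, with $p_2^{-1/2}=6p_q^{-1/q}$. Steps 1–3 used it only for such functions. They give $K(P)\le(96(1+6R))^2$. ∎

**Proof of Theorem 4.** The sequential coupling of [GDK, Proposition 4.4] shows that, under (G),
$$\|P_{\rm SS}(x,\cdot)-P_{\rm SS}(y,\cdot)\|_{\rm TV}\le1-(1-M|x-y|^\beta)^d\qquad\text{when }M|x-y|^\beta\le1.$$
So Proposition 11 applies with $\delta=(Md)^{-1/\beta}$.

The random-scan bound follows from a known projection inequality [Ga; see also Kw], whose proof we include. With $f_i$, $g_i$ and $\Delta=\Delta_{[d]}$ as in Section 2.2,
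$$\Delta\le2\langle f_0,f_0-f_d\rangle=2\sum_i\langle f_0-P_if_0,g_i\rangle\le2\Big(\Delta\sum_i\|f_0-P_if_0\|^2\Big)^{1/2}.$$
Hence $\|f_0\|^2\le K(P_{\rm SS})\Delta\le4d\,K(P_{\rm SS})\,\langle f_0,({\rm Id}-P_{\rm RS})f_0\rangle$. ∎

For Lipschitz potentials the gain is larger.

**Corollary 12.** If $U$ is $L_0$-Lipschitz and (P) holds, then $K(P_{\rm SS})=O(1+L_0^2d/m)$.

The bound of [GDK] under these hypotheses is $O(1+L_0^4d^8/m^2)$.

*Proof.* The log-ratio of the densities $\pi(\cdot\mid x_{-i})$ and $\pi(\cdot\mid y_{-i})$ has oscillation at most $2L_0|x-y|$. By Hoeffding's lemma, their KL divergence is at most $L_0^2|x-y|^2/2$. The chain rule over one sweep and Pinsker's inequality give
$$\|P_{\rm SS}(x,\cdot)-P_{\rm SS}(y,\cdot)\|_{\rm TV}\le\tfrac12L_0\sqrt d\,|x-y|.$$
Apply Proposition 11 with $q=2$ and $\delta=1/(L_0\sqrt d)$. ∎

## 6. What remains open

For the Gaussian in Theorem 3(b), a sweep maps $\mathcal N(x,Q^{-1})$ to $\mathcal N(Gx,Q^{-1})$. Its entropy contraction rate is therefore at most $1-|\lambda|^2$. For $33\le L/c\le\min\{\kappa,\sqrt d\}$, this shows that Theorem 2(b) is optimal up to a factor $O(\log^2d)$. We do not know whether $\log^4d$ can be replaced by $\log^2d$ there. We also do not claim that the dependence on $d$ in Theorem 4 is optimal.

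## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré. *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser, 2008.
- [ALZ] F. Ascolani, H. Lavenant, G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.
- [BR] A. Blanca, M. T. Rafid. Optimal mixing of the systematic scan dynamics via approximate tensorization of entropy. arXiv:2609.05750.
- [Ga] J. Gao. Quantum union bounds for sequential projective measurements. *Phys. Rev. A* 92 (2015).
- [GDK] A. Goyal, G. Deligiannidis, N. Kantas. Mixing time bounds for the Gibbs sampler under isoperimetry. arXiv:2506.22258.
- [GM] J. Gaitonde, E. Mossel. Comparison theorems for the mixing times of systematic and random scan dynamics. SODA 2026; arXiv:2410.11136.
- [KV] Y. Kook, S. S. Vempala. Spectral gaps of Hit-and-Run and Coordinate Hit-and-Run. arXiv:2608.16878.
- [Kw] Y. Kwon. Cost comparisons for random and deterministic scans in component-wise Markov chains. arXiv:2610.01121.
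- [LO] F. Lörler, S. Oberdörster. Quantitative convergence of Hit-and-Run beyond log-concavity via variational hypocoercivity. arXiv:2611.30691.
- [Mc] R. J. McCann. A convexity principle for interacting gases. *Adv. Math.* 128 (1997).
- [O] P. Oswald. On the convergence rate of SOR: a worst case estimate. *Computing* 52 (1994).
- [OV] F. Otto, C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000).
- [RS] G. O. Roberts, S. K. Sahu. Updating schemes, correlation structure, blocking and parameterization for the Gibbs sampler. *J. R. Stat. Soc. B* 59 (1997).
- [SY] R. Sun, Y. Ye. Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version. arXiv:1604.07130.
- [V] C. Villani. *Optimal Transport: Old and New*. Springer, 2009.
- [W] N. Wielens. The essential self-adjointness of generalized Schrödinger operators. *J. Funct. Anal.* 61 (1985).
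- [WW] N.-Y. Wang, L. Wu. Convergence rate and concentration inequalities for Gibbs sampling in high dimension. *Bernoulli* 20 (2014).
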